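\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\met}{\mathscr R}
\newcommand{\Mod}{\mathfrak M}
\newcommand{\mM}{\mathcal M}
\newcommand{\mW}{\mathcal W}
\newcommand{\mU}{\mathcal U}
\newcommand{\mP}{\mathcal P}
\newcommand{\mB}{\mathcal B}
\newcommand{\mK}{\mathfrak K}
\newcommand{\mt}{\mathfrak t}
\newcommand{\e}{\varepsilon}
\newcommand{\hg}{\hat g}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Isom}{Isom}
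\DeclareMathOperator{\Vol}{Vol}

\title[Moduli spaces of PSC metrics]{Moduli spaces of positive scalar curvature metrics on 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If a closed, orientable, prime 3-manifold carries metrics of positive scalar curvature, then their moduli space is contractible. We also show that this fails for certain connected sums. The main tool is a deformation of the space of all metrics, built from the singular Ricci flow, which commutes with the entire diffeomorphism group. It applies to negative lower bounds as well: on a closed hyperbolic 3-manifold, the unit-volume metrics with scalar curvature above a given constant form an empty or contractible space, and so do their isometry classes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $M$ be a closed, connected and orientable 3-manifold, and let $\met$ be the space of its Riemannian metrics of unit volume. For $\sigma\in\R$ we consider
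\[
\met_{R>\sigma}=\{g\in\met:\ R_g>\sigma\},\qquad \Mod_{R>\sigma}=\met_{R>\sigma}/\Diff(M),
\]
where $R_g$ is the scalar curvature and the full diffeomorphism group acts by pull-back. For $\sigma=0$ the normalisation of the volume is immaterial, and $\Mod_{R>0}$ is the \emph{moduli space} of metrics of positive scalar curvature (PSC).

Marques \cite{Mar12} proved that $\Mod_{R>0}$ is path-connected whenever it is not empty. Bamler and Kleiner \cite{BK19} then showed that $\met_{R>0}$ is empty or contractible. Their theorem does not determine the homotopy type of the quotient, since the action is far from free and its stabilisers may have positive dimension. As far as we know, the contractibility of the moduli space has remained open even for $S^3$. We settle the question for prime manifolds.

\begin{theorem}\label{thm:main}
If $M$ is prime, then $\Mod_{R>0}$ is empty or contractible. That is, the moduli space of PSC metrics is contractible for $S^3$, for every spherical space form, and for $S^2\times S^1$.
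\end{theorem}

In dimension two, statements of this kind come from uniformisation (see \cite{CW21} for the disc). In higher dimensions the moduli space can have infinitely many components \cite{KS93}. For the subspace of locally conformally flat PSC metrics, contractibility results for the moduli space were recently obtained by Deng \cite{Den26}.

Theorem \ref{thm:main} is a case of a more general result. We say that $(M,\sigma)$ is
\begin{itemize}
\item \emph{of type} (P) if $M$ carries a PSC metric and $\sigma\le0$;
\item \emph{of type} (H) if $M$ carries a hyperbolic metric $g_{\rm hyp}$ and $\sigma<\sigma_M:=-6\Vol(g_{\rm hyp})^{2/3}$.
\end{itemize}
For hyperbolic $M$ and $\sigma\ge\sigma_M$ the space $\met_{R>\sigma}$ is empty by Perelman's work, see \cite[Section 93]{KL08}.

\begin{theorem}\label{thm:general}
Let $(M,\sigma)$ be of type {\rm(P)} or {\rm(H)}. Then the inclusion $\met_{R>\sigma}\to\met$ is a $\Diff(M)$-equivariant homotopy equivalence. In particular $\met_{R>\sigma}$ is contractible, and $\Mod_{R>\sigma}$ is homotopy equivalent to $\met/\Diff(M)$. If $M$ is prime, then $\Mod_{R>\sigma}$ is contractible.
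\end{theorem}

Our starting point is an idea of Carlotto and Li \cite{CL24}, which continues their earlier work \cite{CL19}. To treat manifolds with boundary, they turn the boundary condition into a reflection symmetry of the double. The singular Ricci flow inherits this symmetry by uniqueness, and they make the whole construction of \cite{BK19} commute with it. Chow and Li \cite{ChL21} extended this to any one compact group $G$, proving that the space of $G$-invariant PSC metrics on a closed 3-manifold is empty or contractible. This is the closest earlier result.

Passing to the moduli space is also a symmetry requirement, but now the deformation must commute with \emph{all isometries between all members of the family at once}. For $\sigma=0$ one might try to assemble the contractions of \cite{ChL21} by equivariant obstruction theory. We construct a single natural deformation instead. Restricting it to fixed point sets recovers, for orientable $M$, the contractibility theorems for PSC metrics in \cite{BK19,ChL21} and for doubling metrics in \cite{CL24}. Those works do not treat $\sigma<0$, where to our knowledge even the contractibility of $\met_{R>\sigma}$ is new.

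The proof has three ingredients. The first reduces the problem to conformal classes. We write $Y$ for the Yamabe constant.

\begin{proposition}\label{prop:conformal}
Let $\sigma\le 0$.
\begin{enumerate}
\item There is a continuous equivariant map $\mathfrak g:\met\to\met$ with $\mathfrak g(h)\in[h]$, such that $\mathfrak g(h)\in\met_{R>\sigma}$ whenever $Y(M,[h])>\sigma$.
\item Any two conformal metrics in $\met$ are joined by a path in $\met$ that depends continuously and equivariantly on them, and lies in $\met_{R>\sigma}$ if its endpoints do.
\end{enumerate}
\end{proposition}

The second ingredient is the core of the paper. A \emph{round ball} in a conformally flat manifold is a conformally embedded closed Euclidean ball. We call \emph{standard} the members of the smallest class of closed connected conformal 3-manifolds that contains the spherical and hyperbolic space forms and is closed under conformal connected sums. Such a sum removes two disjoint round balls, from one manifold or from two, and glues the boundary spheres by a M\"obius map.

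\begin{theorem}\label{thm:deformation}
Let $(M,\sigma)$ be of type {\rm(P)} or {\rm(H)}. There is a continuous, $\Diff(M)$-equivariant family of conformal classes $c(s,u)$ on $M$, for $s\in\met$ and $u\in[0,1]$, such that:
\begin{enumerate}
\item $c(s,0)=[s]$;
\item $c(s,1)$ is standard and $Y(M,c(s,1))>\sigma$;
\item if $s\in\met_{R>\sigma}$, then $Y(M,c(s,u))>\sigma$ for all $u$.
\end{enumerate}
\end{theorem}

The proof is outlined in Section \ref{sec:outline} and carried out in Sections \ref{sec:round} and \ref{sec:induction} and the two appendices. Backward induction in time goes back to \cite{Mar12}. The rounding of high-curvature regions and the removal of discs around the tips of Bryant caps are ideas of \cite{BK19}. The partial homotopies of that paper, however, depend on a triangulation of the parameter space and on many further choices. We replace them by one family of conformal classes on an entire slice of the flow, and modify it by explicit operations whose strength is a function of the curvature. We also stop the flow on components that have become pinched, so that almost extinct components need no separate rounding. The only choices left are numerical parameters, and these can be taken to be functions on $\met/\Diff(M)$.

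The third ingredient identifies the endpoint. We call a metric \emph{geometric} if it is locally homothetic to $S^3$, $\mathbb H^3$ or $S^2\times\R$.

\begin{proposition}\label{prop:geometric}
Let $(M,\sigma)$ be of type {\rm(P)} or {\rm(H)}, with $M$ prime. Every $h\in\met$ with standard conformal class is conformal to a geometric metric $h^\circ\in\met_{R>\sigma}$, which can be chosen continuously and equivariantly in $h$. The classes of the geometric metrics form a contractible subspace of $\Mod_{R>\sigma}$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:general}]
Let $h(s,u)\in c(s,u)$ be the metric with the same volume form as $s$. Join $s$ to $\mathfrak g(s)$ by Proposition \ref{prop:conformal}(2), and then follow the path $u\mapsto\mathfrak g(h(s,u))$. This is an equivariant homotopy of $\met$ that starts at the identity, ends in $\met_{R>\sigma}$ and preserves $\met_{R>\sigma}$. Hence the inclusion is an equivariant homotopy equivalence. The space $\met$ is contractible by linear interpolation and rescaling, and equivariant homotopies descend to orbit spaces.

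If $M$ is prime, continue by joining the final metric $h$ to $h^\circ$. The identity of $\Mod_{R>\sigma}$ is then homotopic to a map into a contractible subspace.
\end{proof}

Primality cannot be dropped. Let $I^*,O^*\subset S^3$ be the binary icosahedral and binary octahedral groups.

\begin{theorem}\label{thm:example}
If $M=(S^3/I^*)\#(S^3/O^*)$, then $H^*(\Mod_{R>0};\Q)\cong H^*(S^3;\Q)$. In particular $\Mod_{R>0}$ is not contractible.
\end{theorem}

This is proved in Section \ref{sec:appl}, together with a version of Theorem \ref{thm:main} for the 3-disc. We do not compute the homotopy type of $\met/\Diff(M)$ for general connected sums.

\medskip
\noindent\textbf{Notation and conventions.} Spaces of tensors carry the smooth topology. We write $f=f_+-f_-$ for the positive and negative parts of a function. The boundary of the unit ball of $\R^3$ has mean curvature $H=2$. For a compact Riemannian 3-manifold $(Z,h)$, possibly disconnected or with boundary, we set
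\[
Q_Z(f)=\int_Z\big(8|\nabla f|^2+Rf^2\big)+2\int_{\partial Z}Hf^2,\qquad Y(Z,h)=\inf_{f\ne0}\frac{Q_Z(f)}{\|f\|_{L^6}^2},
\]
and $Y(\emptyset)=+\infty$. The number $Y$ depends only on the conformal class \cite{Esc92}. From now on $(M,\sigma)$ is of type (P) or (H), so that $\sigma\le0$.

\section{From conformal classes to metrics}\label{sec:conformal}

\begin{proof}[Proof of Proposition \ref{prop:conformal}]
(1) Let $\lambda$ be the first eigenvalue of $-8\Delta_h+R_h$, with eigenfunction $w>0$. If $\lambda\ge0$, let $\mathfrak g(h)$ be the unit-volume multiple of $w^4h$. If $\lambda\le0$, let it be the unique unit-volume metric of constant scalar curvature in $[h]$. The two definitions agree when $\lambda=0$. The first is continuous because $\lambda$ is simple. The second is continuous by uniqueness and the implicit function theorem, since $-8\Delta-4R$ is invertible on functions of mean zero when $R\le0$ is constant. If $\lambda>0$, then $\mathfrak g(h)$ is PSC. Otherwise its scalar curvature equals $Q_M(1)\ge Y(M,[h])$.

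(2) For a positive function $\phi$ we have
\[
R_{\phi^{-1}h}=\phi R_h+2\Delta_h\phi-\frac52\frac{|\nabla\phi|^2}{\phi},\qquad \Vol(\phi^{-1}h)=\int_M\phi^{-3/2}.
\]
The first expression is concave in $\phi$ and the second is convex. So if $h$ and $\phi^{-1}h$ lie in $\met_{R>\sigma}$, the metrics $(1-v+v\phi)^{-1}h$, $v\in[0,1]$, have $R>\sigma$ and volume at most one. Scaling them up to unit volume preserves $R>\sigma$, because $\sigma\le0$.
\end{proof}

We shall use that the developing map of a conformally flat metric depends continuously on the metric, once it is normalised at a point. Indeed, it is obtained by integrating an ordinary differential equation along curves.

\begin{proof}[Proof of Proposition \ref{prop:geometric}]
A simply connected standard manifold is conformal to $S^3$ by Kuiper's theorem \cite{Kui49}. A conformal sum with $S^3$ only replaces a round ball by a round ball, so it does not change the conformal type. By induction on the number of sums, a standard structure on the prime manifold $M$ is therefore a space form or a self-sum of $S^3$.

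If $M$ is hyperbolic, put $h^\circ=\mathfrak g(h)$. If $M$ is spherical, the conformal class of the universal cover contains exactly one metric of curvature one for which the volume measure of $h$ has its centre of mass at the origin of $\R^4$. This metric depends continuously on the data \cite{DE86}, and by uniqueness it descends to $M$. Let $h^\circ$ be its unit-volume multiple. In both cases the geometric metrics in $\met$ form a single orbit, by Mostow rigidity and by de Rham's theorem \cite{dR50} respectively.

A self-sum of $S^3$ is the quotient of $\R^3\setminus\{0\}$ by a loxodromic map $x\mapsto e^{L}Ax$, with $L>0$ and $A\in SO(3)$. Let $h^\circ$ be the unit-volume multiple of $|x|^{-2}|dx|^2$. It is determined by the developing map and the two fixed points of the holonomy, so it is continuous and equivariant in $h$. The number $L$ and the rotation angle of $A$ identify the space of isometry classes of such metrics with $(0,\infty)\times[0,\pi]$.
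\end{proof}

\section{Outline of the construction of the natural deformation}\label{sec:outline}

In this section we prove Theorem \ref{thm:deformation}, assuming three propositions that are established afterwards. The parameter space is all of $\met$, and constants are chosen by the following principle.

\begin{lemma}\label{lem:choice}
Consider a $\Diff(M)$-invariant property of pairs $(s,\e)\in\met\times(0,\infty)$. Suppose that every $s_0$ has a neighbourhood $U$ such that the property holds on $U\times(0,\e_0]$ for some $\e_0>0$. Then it holds for all pairs $(s,\e(s))$, for a suitable continuous invariant function $\e:\met\to(0,\infty)$.
\end{lemma}

\begin{proof}
The space $\met/\Diff(M)$ is metrisable \cite{Fis70,Bou75} and the quotient map is open. Average the local constants $\e_0$ with a partition of unity on the quotient.
\end{proof}

Whenever we take a parameter depending on $s$ to be small or large, we mean that it is chosen in this way.

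We use the language of \cite{KL17,BK19}. A singular Ricci flow is a spacetime $\mM$ with a time function $\mt$, a time vector field $\partial_\mt$, and a metric $g$ on the slices $\mM_t$, whose scalar curvature we call $R$. An object on a family of flows is \emph{continuous} if it is transversely continuous in the smooth topology. It is \emph{natural} if it is preserved by the isometries between flows that extend isometries of the initial data. We need the following results.

\begin{theorem}\label{thm:flow}
\begin{enumerate}
\item \cite{KL17,BK22}, \cite[Section 4]{BK19}. Every continuous family of metrics on $M$ is the family of initial slices of a continuous family of singular Ricci flows. Every isometry between two initial slices extends to an isometry of the flows.
\item \cite[Section 4]{BK19}. For all $C$ and $T$, the set $\{R\le C,\ \mt\le T\}$ is proper over the parameter space.
\item \cite[Section 3]{BK19}. Given $\e$ and $T$ there is $C$, locally uniform in the parameter, with the following property. At any point with $R\ge C$ and $\mt\le T$, the pointed time slice, rescaled so that $R=1$ there, is $\e$-close to a pointed time slice of an orientable $\kappa$-solution.
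\item \cite{KL17}. Positive scalar curvature is preserved. If $R\ge-A$ on $\mM_0$, with $A>0$, then $R\ge -A/(1+\frac23At)$ on $\mM_t$ and $\Vol(\mM_t)\le(1+\frac23At)^{3/2}\Vol(\mM_0)$.
\item \cite[Section 2]{BK23}, after Perelman. If $M$ carries a PSC metric, then $\mM_t=\emptyset$ for large $t$. If $M$ is hyperbolic, then $(\mM_t,g/4t)$ converges smoothly, up to diffeomorphisms, to $(M,g_{\rm hyp})$.
\end{enumerate}
\end{theorem}

We also need the structure of orientable three-dimensional $\kappa$-solutions. Their normalised pointed time slices, other than the round ones, subconverge to slices of $\kappa$-solutions \cite{Per02,KL08}. The non-compact ones are the round cylinder, its $\mathbb Z_2$-quotient and the Bryant soliton \cite{Bre20}. The compact ones have positive curvature, and are round or rotationally symmetric \cite{BK21,BDS21}.

For such a slice let $P=\inf\lambda_{\min}(\Ric)/R$, which vanishes precisely in the non-compact case. Let $\mK_\eta$ be the set of normalised pointed slices with $P\le5\eta$, where $0<\eta<1/15$. Compactness has three consequences.
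\begin{itemize}
\item[(K1)] As $\eta\to0$, the members of $\mK_\eta$ approach the non-compact models, with arbitrary base points.
\item[(K2)] Slices with $P\ge\eta$ are compact. Their diameter and the ratio $\max R/\min R$ are bounded by a constant $C_0(\eta)/2$.
\item[(K3)] Slices with $P<\eta$ contain a point with $\lambda_{\min}(\Ric)<\frac32\eta R$, at a distance from the base point that is bounded in terms of $\eta$.
\end{itemize}
Universal constants $\e\ll\eta\ll1$ will be fixed in Section \ref{sec:round}. We put $C_0=C_0(\eta)$ and $a=1/(4C_0)$.

\medskip
\noindent\emph{Preparing the initial data.} Let $\mP=\{s\in\met:R_s\ge\sigma\}$, a closed invariant set. Run the classical Ricci flow from $s\in\met$ for a short time. If $s\in\mP$, then $s$ is not an Einstein metric with $R=\sigma$, by our assumption on $(M,\sigma)$. The strong maximum principle therefore gives, for $t>0$,
\[
R>\sigma/(1-\tfrac23\sigma t),\qquad \Vol\le(1-\tfrac23\sigma t)^{3/2}.
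\]
Hence $\min R\cdot\Vol^{2/3}>\sigma$, and so $Y>\sigma$. Let $\mM^s$ be the singular Ricci flow starting from the final metric. By Theorem \ref{thm:flow}(4), for $s\in\mP$ and all $t$,
\begin{equation}\label{eq:lower}
R>0\ \text{ on }\mM^s_t\quad\text{if }\sigma=0,\qquad\quad \|R_-\|_{L^{3/2}(\mM^s_t)}<-\sigma\quad\text{if }\sigma<0 .
\end{equation}

Next we choose a large time $T=T(s)$. In type (P) we require $\mM^s_T=\emptyset$. In type (H) we require $\mM^s_T$ to be so close to hyperbolic, up to scale, that it has $R<0$ and its normalised Ricci flow converges exponentially to a metric of constant curvature \cite{Ye93}.

These requirements are locally uniform. Indeed, suppose that they hold, with room to spare, for $s_0$ on $[T_0,T_0+1]$. For $s$ near $s_0$, Theorem \ref{thm:flow}(2) shows that over this interval $\mM^s$ is the disjoint union of a smooth flow close to $\mM^{s_0}$ and a remainder on which $R>2$. By the maximum principle the remainder is extinct before time $T_0+1$. From then on the flow is classical or empty.

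Finally we rescale each $\mM^s$ parabolically by a large factor, and $T$ with it. This does not affect \eqref{eq:lower}. We may thus assume that $|R|<a$ on $\mM^s_0$, and that the conclusion of Theorem \ref{thm:flow}(3) holds wherever $R\ge1$ and $\mt\le4T$.

\medskip
\noindent\emph{Stopping the pinched components.} For a point $x$ in a component $C$ of a time slice, let $m(x)$ be the supremum of the numbers $m\geq0$ such that
\[
\Ric\ge m\eta Rg\quad\text{and}\quad R\ge ma\qquad\text{on }C,
\]
with $m(x)=0$ if there are none. Set
\[
\Pi=m+\mt/T,\qquad\mW=\{\Pi<4\}.
\]

\begin{lemma}\label{lem:pinch}
If $\e$ is small in terms of $\eta$, the following hold.
\begin{enumerate}
\item The function $m$ is continuous on the whole family, and is positive only on compact components with $\Ric>0$. The function $\Pi$ increases strictly along every curve on which $\mt$ does.
\item Every point of $\mW$ with $R\ge1$ is $\e$-close to a member of $\mK_\eta$.
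\item On a component in $\mW$ with $m\ge2$ and $\max R\ge1$, we have $\max R\le C_0\min R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A compact component persists for nearby times and parameters, and $m$ is continuous there. On a non-compact component $R$ is unbounded, by Theorem \ref{thm:flow}(2). By Theorem \ref{thm:flow}(3), and by (K2) and (K3) with arbitrarily small $\eta$, such a component contains points with $R>0$ where $\lambda_{\min}(\Ric)/R$ is below any given positive number. These points persist in nearby slices. Hence $m$ vanishes and is continuous there too. Where $m>0$ the flow is classical, and $m$ is non-decreasing by \cite{Ham82}.

(2) If the model had $P>5\eta$, then by (K2) the whole component would be close to it. This would give $m\ge4$.

(3) By (K3), the model at a maximum point of $R$ has $P\ge\eta$. Now apply (K2).
\end{proof}

For $0\le\tau\le T$ we define the \emph{stopped slice}
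\[
N^s_\tau=\{\mt=\tau,\ \Pi\le3\}\cup\{\mt\le\tau,\ \Pi=3\}\subset\mM^s .
\]
It is a closed subset and a disjoint union of components of time slices. Those with $\Pi=3$ have $m\ge2$. By Lemma \ref{lem:pinch}(1), the time at which a component reaches $\Pi=3$ depends continuously on $s$. So the $N^s_\tau$ form a continuous family of 3-manifolds, with $N^s_0=\mM^s_0=M$.

\medskip
\noindent\emph{Rounding.} The next notion is a variant of the spherical structures of \cite{BK19}.

\begin{definition}
A \emph{spherical structure} on an open subset of a 3-manifold consists of a discrete set of \emph{tips} and a foliation of its complement by closed \emph{leaves}, each equipped with a smoothly varying metric of curvature one. Near a tip, the leaves and their metrics come from a given action of $O(3)$ conjugate to the linear one. A \emph{chart} is a local diffeomorphism from $S^2\times I$, with coordinates $(\vartheta,z)$, which maps each $S^2\times\{z\}$ onto a leaf by a local isometry. A metric is \emph{compatible} if it is invariant near the tips and has the form
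\begin{equation}\label{eq:compatible}
\alpha(z)^2\,|d\vartheta+X(z)\vartheta\,dz|^2+\beta(z)^2dz^2,\qquad X(z)\in\mathfrak{so}(3),
\end{equation}
in every chart.
\end{definition}

Two charts differ locally by $(\vartheta,z)\mapsto(A(z)\vartheta,\zeta(z))$ with $A(z)\in O(3)$, and $A$ can be chosen to make $X=0$. For a structure depending smoothly on time, a vector field $V$ with $V\mt=1$ \emph{preserves} the structure if its flow takes charts to charts and intertwines the actions at the tips. Such a flow pulls compatible metrics back to compatible metrics.

\begin{proposition}\label{prop:round}
There are constants $1\ll\Lambda_0\ll\Lambda$, a metric $\hg$ on the time slices of $\mW$, and a vector field $V$ on $\mW$ with $V\mt=1$, both continuous and natural, with the following properties. Here $S$ is the scalar curvature of $\hg$.
\begin{enumerate}
\item We have $\hg=g$ near $\{R\le1\}$, and $R/2\le S\le2R$ on $\{R\ge1\}$.
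\item The set $\mU=\{S>\Lambda_0\}$ has a continuous natural spherical structure, which is preserved by $V$ and with which $\hg$ is compatible.
\item Let $p$ be a tip with $S(p)\ge\Lambda/4$. For $\frac1{40}\le\kappa<1$, let $B_p(\kappa)$ be the component of $p$ in $\{S\ge\kappa S(p)\}$, within its time slice. Then $B_p(\kappa)\subset\mU$ is a closed ball on which $\hg$ is rotationally symmetric and $S$ has negative radial derivative away from $p$. The balls $B_p(\frac1{40})$ are pairwise disjoint.
\item If $S(z)\ge\Lambda$ and $VS(z)\le0$, then $z\in B_p(\frac12)$ for some tip $p$.
\item On a component with $m\ge2$ the metric $\hg$ has $\Ric>0$. Such a component lies in $\mU$ if $\max S\ge\Lambda/4$.
\item Each $N^s_\tau$ contains a compact domain $Z_*$, bounded by spherical leaves, with $\{S\le2\Lambda_0\}\subset Z_*\subset\{S<\Lambda/200\}$. If $s\in\mP$, then $Y(Z_*,\hg)>\sigma$.
\end{enumerate}
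\end{proposition}

On $\mU$ the function $S$ is constant along leaves. Tips, and leaves diffeomorphic to $\RP^2$, consist of critical points. Hence, for a regular value $\ell>\Lambda_0$, the set
\[
Z_\ell=\{S\le\ell\}\cap N^s_\tau
\]
is a compact domain bounded by spherical leaves. By properness, $\ell$ remains regular for nearby parameters, and $Z_\ell$ varies continuously.

We call a compact conformally flat manifold with round boundary spheres \emph{standard} if capping it with round balls produces a union of standard closed manifolds.

\begin{definition}\label{def:partial}
Let $\tau\le T$ be a non-negative continuous invariant function of $s$, and let $b\in[\Lambda,2\Lambda)$. A \emph{partial deformation of level $b$ at time $\tau$} is a continuous natural family of conformal classes $(c_u)_{u\in\R}$ on the manifolds $N^s_{\tau(s)}$ such that:
\begin{enumerate}
\item[(i)] for some $n$, we have $c_u=[\hg]$ for $u\le-n$, and $c_u=:c_\infty$ is constant for $u\ge n$;
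\item[(ii)] $c_u=[\hg]$ on $\{S>b\}$;
\item[(iii)] for every $s$ and every regular value $\ell>b$, the domain $Z_\ell$ is good.
\end{enumerate}
Here a compact domain $Z\subset N^s_\tau$ is \emph{good} if $(Z,c_\infty)$ is standard, $Y(Z,c_\infty)>\sigma$ and, when $s\in\mP$, $Y(Z,c_u)>\sigma$ for all $u$.
\end{definition}

\begin{proposition}\label{prop:base}
There is a partial deformation of level $\Lambda$ at time $T$.
\end{proposition}

\begin{proposition}\label{prop:step}
There is a continuous invariant function $\theta>0$ with the following property. Let $0\le\tau'\le\tau\le T$ be continuous invariant functions with $\tau-\tau'\le\theta$, and let $\Lambda\le b<b'<2\Lambda$. Then every partial deformation of level $b$ at time $\tau$ gives one of level $b'$ at time $\tau'$. The two coincide at those $s$ where $\tau(s)=0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:deformation}]
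Put $\tau_j=\max\{T-j\theta,0\}$. By induction we obtain partial deformations of level $(2-2^{-j})\Lambda$ at the times $\tau_j$. Near any $s_0$ we have $\tau_j=0$ for large $j$, and from then on nothing changes there. In the limit we get a continuous natural family $c_u$ on $N^s_0=M$, which extends continuously to $u\in[-\infty,\infty]$. It is $\Diff(M)$-equivariant by Theorem \ref{thm:flow}(1). Since $S<1$ on $N^s_0$, condition (iii) says that $M$ itself is good. Precede this path by the short classical Ricci flow used to prepare the initial data, and reparametrise.
\end{proof}

\section{Construction of natural round structures}\label{sec:round}

We now prove Proposition \ref{prop:round}. The first two steps follow the rounding procedure of \cite[Section 5]{BK19}, see also \cite[Section 5]{CL24}, in a form that visibly involves no choices.

Let $\delta$ be a small universal constant, dictated by the second and fourth steps. Normalise the Bryant soliton by $R=1$ at its tip. Fix $D$ so large that all its points at distance at least $D/2$ from the tip have $R<1/100$ and are centres of $\delta$-necks. We then choose, in this order, $\eta$ small, $\e$ small, $\Lambda_0$ large and $\Lambda$ large.

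By (K1) and Lemma \ref{lem:pinch}(2), around each point of $\mW$ with $R\ge1$ the slice is as close as we wish to a non-compact model, on a ball of normalised radius much larger than $D$. We work near $\{R\ge\Lambda_0/8\}$. For $\Lambda_0$ large we have $R\ge1$ on all the balls involved.

\medskip
\noindent\emph{First step: caps.} Call $p$ a \emph{tip} if $\nabla R(p)=0$ and $\Ric\ge\frac14Rg$ at $p$. In the non-compact models this happens only at the tip of the Bryant soliton, where $\Ric=\frac13Rg$ and $\nabla^2R<0$. Hence the tips form a closed set, and by the implicit function theorem they move smoothly in $t$ and continuously in $s$. Write $d_p=R(p)^{1/2}d(p,\cdot)$. The region $\{d_p<10D\}$ is close to a Bryant cap and contains no other tip.

Let $\bar g$ be the average of $g$ under the orthogonal group of $T_p\mM_t$, acting through $\exp_p$. Interpolating with a fixed cutoff function of $d_p$, define a metric $g_1$ equal to $\bar g$ on $\{d_p\le2D\}$ and to $g$ outside all the sets $\{d_p\le3D\}$.

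An orthonormal frame along the curve of tips gives normal coordinates, in which $\partial_\mt=\partial_t+W$ for a spatial field $W$. Requiring the differential of $W$ at the origin to be symmetric is an ordinary differential equation for the frame, and determines it up to a constant orthogonal map. Let $\bar W$ be the $O(3)$-average of $W$, and put $V_1=\partial_t+\bar W$. This field does not depend on the remaining freedom.

\medskip
\noindent\emph{Second step: necks.} A point with $d_p>D$ for all tips $p$ is the centre of a $2\delta$-neck for $g_1$, possibly after passing to a local double cover. Through such a point passes a unique sphere of constant mean curvature that is close to a cross-section. These spheres form a foliation depending smoothly on the metric \cite[Section C2]{Ham97}. They are our leaves. On $\{D<d_p<2D\}$ they are the distance spheres about $p$, by uniqueness. On each leaf take the unique metric of curvature one, conformal to the induced metric, for which the induced area measure has vanishing centre of mass \cite{DE86}. Together with the first step, this defines a spherical structure.

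In a chart write
\[
g_1=\gamma_z(d\vartheta+B\,dz,\,d\vartheta+B\,dz)+\nu^2dz^2 .
\]
Replace $\gamma_z$ by the multiple of $|d\vartheta|^2$ of the same area, $\nu$ by its mean over $S^2$, and $B$ by its $L^2(S^2)$-projection $X(z)\vartheta$ to the Killing fields. A change of chart rotates and rescales these data and adds a Killing field to $B$. So the resulting compatible metric $g_2$ is independent of the chart. It equals $g_1$ on $\{D<d_p<2D\}$, and we extend it by $g_1$ over the caps.

In a time-dependent chart write $\partial_\mt=\partial_t+\xi\,(\partial_z-X\vartheta)+B'$, with $B'$ tangent to the leaves. Replace $\xi$ by its mean and $B'$ by its Killing projection. The resulting field is again independent of the chart, and it preserves the structure. Join it to $V_1$ on $\{D<d_p<2D\}$ by a fixed cutoff function of $d_p$, and call the result $V_2$. Since the cutoff is constant on leaves, $V_2$ preserves the structure. Being canonical, all these objects descend from the local double covers.

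\medskip
\noindent\emph{Third step: interpolation and estimates.} Let $\chi(R)$ be a fixed cutoff function that vanishes for $R\le\Lambda_0/6$ and equals one for $R\ge\Lambda_0/4$. Set
\[
\hg=g+\chi(R)(g_2-g),\qquad V=\partial_\mt+\chi(R)(V_2-\partial_\mt).
\]
These objects are continuous and natural.

On a member of $\mK_\eta$ the construction changes nothing. Indeed, $SO(3)$ acts there isometrically, independently of time. It fixes the isolated tips. It also preserves each leaf, since it cannot act non-trivially on a one-dimensional leaf space. So the leaves are the orbits.

The output of the construction near a point depends continuously on the geometry of a ball of bounded normalised radius. The same holds for its time derivatives, by the Ricci flow equation. Hence, for fixed $\eta$, the differences $\hg-g$ and $V-\partial_\mt$ tend to zero with $\e$, together with any given number of derivatives, in scale-invariant norms.

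This gives (1) and (2). Property (5) follows from $\Ric\ge2\eta Rg$ and Lemma \ref{lem:pinch}(3). On the Bryant soliton, with $\Ric=\nabla^2f$, we have
\[
\nabla R=-2\Ric(\nabla f),\qquad\partial_tR=2\Ric(\nabla f,\nabla f),
\]
and $\nabla f$ vanishes only at the tip. Together with $\nabla^2R<0$ at the tip, the first identity gives (3). For the disjointness, note that two tips whose balls meet have curvatures within a factor $40$ of each other, so one would lie in the region $\{d_p<10D\}$ of the other. On the cylinder $\partial_tR=R^2$, and the Bryant soliton is asymptotically cylindrical. So $\partial_tR/R^2$ has a positive lower bound on the non-compact models, outside any fixed neighbourhood of the tip. This gives (4).

\medskip
\noindent\emph{Fourth step: the domain $Z_*$.} Choose a regular value $\ell_0$ of $S$ on $N^s_\tau$ in $(C_1\Lambda_0,2C_1\Lambda_0)$, where $C_1$ is large in terms of $D$. If a boundary leaf of $Z_{\ell_0}$ lies in some $\{d_p\le2D\}$, add to $Z_{\ell_0}$ the ball about $p$ that it bounds. Then discard the components contained in $\{S>2\Lambda_0\}$, and call the result $Z_*$. For $\Lambda$ large it satisfies the inclusions in (6).

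Every boundary leaf of $Z_*$ is central in a $3\delta$-neck, possibly in a double cover. Its inward collar of normalised length $10$ lies in $\{S>2\Lambda_0\}$. This collar meets neither another boundary leaf nor a leaf $\RP^2$, for otherwise the component would have been discarded. So the collars of normalised length one are embedded in $Z_*$ and disjoint.

At unit scale we have $|H|\le C\delta$ on the boundary leaf, and $\int f^2$ over the leaf is bounded by $C\int(|\nabla f|^2+Sf^2)$ over the collar. For small $\delta$ it follows that
\[
Q_{Z_*}(f)\ge\int_{Z_*}\Big(4|\nabla f|^2+\tfrac12S_+f^2-S_-f^2\Big).
\]
By (1), $S$ and $R$ have the same sign and $S_-=R_-$. If $s\in\mP$, then \eqref{eq:lower} and the Sobolev and H\"older inequalities give $Y(Z_*,\hg)>\sigma$. This completes the proof of Proposition \ref{prop:round}.\qed

\section{Partial deformations and backward-in-time induction}\label{sec:induction}

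\begin{proof}[Proof of Proposition \ref{prop:base}]
The components of $N^s_T$ are compact. On each of them $\hg$ has $\Ric>0$, except for the almost hyperbolic component $\mM^s_T$ in type (H). The normalised Ricci flow from $\hg$ converges on each component to a metric of constant curvature. The convergence is exponential and locally uniform in the initial metric \cite{Ham82,Ye93}, so the flow depends continuously on its data up to and including time $\infty$.

Assign to each component a weight $w\in[0,1]$, given by a fixed continuous function of $\max S$ that equals $1$ below $\Lambda/4$ and $0$ above $\Lambda/2$. For $u\in[0,1]$ let $c_u$ be the class of the normalised flow at time $uw/(1-uw)$, and extend constantly to $u\in\R$. Conditions (i) and (ii) are clear.

A component with $w=1$ ends at a space form. A component with $w<1$ lies in $\mU$, by Proposition \ref{prop:round}(5). It is therefore a rotationally symmetric $S^3$ or $\RP^3$, and it remains so under the flow. A component that meets $Z_\ell$ without being contained in it has $w=0$. By Lemma \ref{lem:enlarge}, $(Z_\ell,c_\infty)$ is standard, and all components of $Z_\ell$ other than $\mM^s_T$ have $Y>0$ for all $u$. On $\mM^s_T$ we have $Y=\sigma_M>\sigma$ at $u=1$. If $s\in\mP$, then $Y>\sigma$ there for all $u$, by \eqref{eq:lower}. Inequality \eqref{eq:glue} now gives (iii).
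\end{proof}

For the inductive step we would like to transport $c_u$ backwards along $V$. The obstacle is that $S$ may increase backwards in time, so that the set where $c_u\ne[\hg]$ could leave $\{S\le b'\}$. By Proposition \ref{prop:round}(4) this happens only near tips, and there we first make the deformation trivial.

Call a tip $p\in N_\tau$ \emph{marked} if $S(p)\in(\Lambda/2,5\Lambda)$. Let $\mB$ be the union of the interiors of the balls $B_p(\frac1{20})$ over the marked tips. It is open in the total space of the family $N_\tau$. The next statement is proved in Appendix \ref{app:disc}.

\begin{proposition}\label{prop:disc}
Let $(c_u)$ be a partial deformation of level $b$ at time $\tau$, and let $b<b_1<2\Lambda$. There is a continuous natural family $(\tilde c_u)$ satisfying {\rm(i)} and {\rm(ii)} of Definition \ref{def:partial} such that:
\begin{enumerate}
\item $\tilde c_u=[\hg]$ on $\mB$;
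\item for every $s$ there is a regular value $\ell\in(b,b_1)$ such that $Z_\ell\setminus\mB$ is good for $(\tilde c_u)$;
\item $\tilde c_u=c_u$ at those $s$ for which $N^s_\tau$ contains no tip.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:step}]
The set $\{S\le5\Lambda,\ \Pi\le3,\ \mt\le T\}$ is proper over $\met$. We can therefore choose $\theta$ so that the flow $\Phi_r$ of $V$ is defined on this set for $|r|\le\theta$, as long as $\mt\ge0$, and changes $S$ by less than $\Lambda_0/100$ and $\Pi$ by less than $1/2$. Fix $b<b_1<b_2<b'$, and let $(\tilde c_u)$ be given by Proposition \ref{prop:disc}.

\medskip
\noindent\emph{First step: a slowed-down flow.} Let $x\in N_{\tau'}$ with $S(x)\le5\Lambda$, and let $t\in[\tau',\tau]$. The trajectory of $x$ reaches $N_t$ after a time $d_t(x)\in[0,\theta]$. If $\Pi(x)<5/2$, then $d_t(x)=t-\tau'$. Otherwise $x$ lies in a compact component with $\Ric>0$, which evolves classically until it is stopped. In both cases $d_t$ is constant on components, and it is continuous in all variables.

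Fix a smooth function $\varphi:\R\to[0,1]$ equal to $1$ below $b_2$ and to $0$ above $b'$. Solve
\[
\frac{dr}{dv}=\varphi\big(S(\Phi_r(x))\big),\qquad r(0)=0,
\]
and let $r_t(x)$ be the value at $v=d_t(x)$. Put $r_t=0$ on $\{S\ge b'\}$. Define metrics on $N_{\tau'}$ by
\[
k_t(x)=(\Phi_r^*\hg)(x)\big|_{r=r_t(x)}.
\]
They are smooth, continuous and natural. Moreover $k_{\tau'}=\hg$, and $k_t=\hg$ on $\{S\ge b'\}$.

The trajectories starting in $\{S>\frac32\Lambda_0\}$ stay in $\mU$. On this set each $\Phi_r^*\hg$ is compatible and $r_t$ is constant on leaves. Substituting $r=r_t(z)$ in the coefficients of \eqref{eq:compatible}, we see that
\begin{equation}\label{eq:kcomp}
k_t\text{ is compatible on }\{S>\tfrac32\Lambda_0\}\cap N_{\tau'}.
\end{equation}

Let $s\in\mP$, and let $\ell'>b'$ be a regular value on $N^s_{\tau'}$. Flow the domain $Z_*\subset N^s_t$ back to $N^s_{\tau'}$. Along the way $\varphi=1$, so its image, with the metric $k_t$, is isometric to $(Z_*,\hg)$. This image lies in $Z_{\ell'}$ and contains a neighbourhood of $\{S\le\frac32\Lambda_0\}$. By Proposition \ref{prop:round}(6), \eqref{eq:kcomp} and Lemma \ref{lem:enlarge},
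\begin{equation}\label{eq:kY}
Y(Z_{\ell'},k_t)>\sigma\qquad\text{for all }t\in[\tau',\tau].
\end{equation}

\medskip
\noindent\emph{Second step: backward trajectories.} We claim that if $x\in N_\tau\setminus\mB$ and $S(x)\le b_1$, then $S\le b_1$ along the trajectory from $N_{\tau'}$ to $x$.

Suppose not. Then the trajectory contains a point $z$ with $S(z)>b_1$ and $VS(z)<0$. By Proposition \ref{prop:round}(4), $z\in B_q(\frac12)$ for a tip $q$, and $\Lambda<S(q)\le2S(z)<4.1\Lambda$. Flow the ball about $q$ bounded by the leaf of $z$ forward to $N_\tau$. (If $z=q$, this ball is a point.) Its image is connected and contains $x$ and a tip $p$. On this image $0.9\Lambda<S<4.2\Lambda$. Thus $p$ is marked and $x$ lies in the interior of $B_p(\frac1{20})$, a contradiction.

\medskip
\noindent\emph{Third step: transport.} Let $O\subset N_{\tau'}$ be the open set of points whose trajectory to $N_\tau$ stays in $\{S<b_2\}$. The map $F(x)=\Phi_{d_\tau(x)}(x)$ embeds $O$ into $N_\tau$, and $k_\tau=F^*\hg$ on $O$. By the second step, $F(O)\supset\{S\le b_1\}\setminus\mB$.

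The classes $\tilde c_u$ equal $[\hg]$ outside $E=\{S\le b\}\setminus\mB$. The set $E$ is proper over $\met$, and hence so is $F^{-1}(E)\subset O$. Therefore
\[
c'_u=\begin{cases}F^*\tilde c_u&\text{on }O,\\ [k_\tau]&\text{on }N_{\tau'}\setminus F^{-1}(E)\end{cases}
\]
is well defined, continuous and natural. It equals $[k_\tau]$ for $u\le-n$. Redefine it on $[-n-1,-n]$ as the path $[k_t]$, $t\in[\tau',\tau]$, parametrised linearly, and as $[\hg]$ before that. Then (i) holds, and (ii) holds with level $b'$.

It remains to check (iii). Fix $s$ and a regular value $\ell'>b'$ on $N^s_{\tau'}$. The inserted path is covered by \eqref{eq:kY}. For the other values of $u$, take $\ell$ from Proposition \ref{prop:disc}(2) and put $Z'=F^{-1}(Z_\ell\setminus\mB)$. This domain is good for $F^*\tilde c_u$. It lies in $Z_{\ell'}$, is bounded by spherical leaves, and contains a neighbourhood of $\{S\le\frac32\Lambda_0\}$. Outside it $c'_u=[k_\tau]$, and $k_\tau$ is compatible there by \eqref{eq:kcomp}. Lemma \ref{lem:enlarge} shows that $Z_{\ell'}$ is good.

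Finally, if $\tau(s)=0$ then there are no tips and $F$ is the identity, so nothing has changed.
\end{proof}

\section{Applications to connected sums and to the disc}\label{sec:appl}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Write $M=P_1\#P_2$, with $P_i=\Gamma_i\backslash S^3$, $\Gamma_1=I^*$ and $\Gamma_2=O^*$. We denote homotopy quotients by $\hq$.

A closed orientable 3-manifold with a non-trivial circle action is Seifert fibred, or is a connected sum of lens spaces and copies of $S^2\times S^1$ \cite{Ray68}. So every metric on $M$ has a finite isometry group. By Ebin's slice theorem \cite{Ebi70}, the map $\met_{R>0}\hq\Diff(M)\to\Mod_{R>0}$ is locally modelled on $\Sigma\hq G\to\Sigma/G$, with $G$ finite. By the Leray spectral sequence it is an isomorphism in rational cohomology. Since $\met_{R>0}$ is contractible,
\[
H^*(\Mod_{R>0};\Q)\cong H^*(B\Diff(M);\Q).
\]

For a sum of two irreducible manifolds, the stabiliser of the connected sum sphere is homotopy equivalent to $\Diff(M)$ \cite{Hat81}; see also \cite{BBS24}. Here the two sides cannot be exchanged. By the generalised Smale conjecture \cite{BK23}, $\Diff(P_i)\simeq\Isom(P_i)$. Each $\Gamma_i$ is its own normaliser in $S^3$, so $\Isom(P_i)=SO(3)$, acting by right multiplication. In particular, all diffeomorphisms preserve the orientation. Cutting along the sphere and using $\Diff^+(S^2)\simeq SO(3)$, we find
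\[
B\Diff(M)\simeq(F_1\times F_2)\hq SO(3),\qquad F_i={\rm Fr}(P_i)\hq\Diff(P_i),
\]
where ${\rm Fr}$ is the bundle of oriented frames and $SO(3)$ acts as its structure group.

Now ${\rm Fr}(P_i)\simeq\Gamma_i\backslash SO(4)$. The group $\Isom(P_i)$ acts freely on this space, with quotient $\bar\Gamma_i\backslash SO(3)$, where $\bar\Gamma_i=\Gamma_i/\{\pm1\}$. The structure group acts on the quotient by right multiplication. Hence
\[
B\Diff(M)\simeq SO(3)\hq(\bar\Gamma_1\times\bar\Gamma_2),
\]
for the action by left and right translations. Translations act trivially on cohomology, so this space has the rational cohomology of $SO(3)$, which is that of $S^3$.
\end{proof}

We close by returning to the setting of \cite{CL24}. Let $f$ be the equatorial reflection of $S^3$. The \emph{doubling} metrics on the 3-disc are the halves of the $f$-invariant metrics on $S^3$. Their moduli space is the quotient by the group of diffeomorphisms that commute with $f$ and preserve each hemisphere.

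\begin{corollary}
The moduli space of doubling PSC metrics on the 3-disc is contractible.
\end{corollary}

\begin{proof}
The homotopy in the proof of Theorem \ref{thm:main} is equivariant, so it preserves $f$-invariance and descends to this moduli space. It ends at round metrics of unit volume for which $f$ is a reflection. These form a single orbit.
\end{proof}

\appendix

\section{Operations that preserve the Yamabe inequality}\label{app:yamabe}

The following lemmas play the role of the results on PSC-conformal metrics in \cite[Section 6]{BK19} and \cite[Appendix B]{CL24}. Recall that $\sigma\le0$.

\begin{lemma}\label{lem:enlarge}
Let $(Z,h)$ be the union of two compact domains $Z'$ and $W$, meeting along boundary components; $Z'$ may be empty. Suppose that $W$ is a union of leaves and tips of a spherical structure, that it is bounded by spherical leaves, and that $h$ is conformal on $W$ to a compatible metric. If $Y(Z',h)>\sigma$, then $Y(Z,h)>\sigma$. If $Z'$ is standard, then so is $Z$.
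\end{lemma}

\begin{proof}
Take $X=0$ in \eqref{eq:compatible} and divide by $\alpha^2$. We see that each component of $W$ is conformal to a hemisphere, to $S^2\times[0,L]$, to $(S^2\times[-L,L])/\mathbb Z_2$, or to a closed quotient of the round sphere or cylinder. These have $R>0$ and totally geodesic boundary, so $Y(W,h)>0$. They are also standard. Capping $Z$ produces conformal connected sums of the capped components of $Z'$ and $W$, which proves the last assertion.

The boundary terms along $Z'\cap W$ cancel. So for some $\mu>0$,
\begin{equation}\label{eq:glue}
Q_Z(f)=Q_{Z'}(f)+Q_W(f)\ge(\sigma+\mu)\|f\|^2_{L^6(Z')}+\mu\|f\|^2_{L^6(W)}\ge(\sigma+\mu)\|f\|^2_{L^6(Z)} .
\end{equation}
In the last step we used $\sigma\le0$ and $\|f\|^2_{L^6(Z)}\le\|f\|^2_{L^6(Z')}+\|f\|^2_{L^6(W)}$.
\end{proof}

Logarithmic cutoffs are a classical tool for such problems, cf.\ \cite{Kob87}. For small $\rho>0$, let $\chi_\rho(x)$ be a fixed smooth function of $\log|x|/\log\rho$, with values in $[0,1]$, equal to $1$ for $|x|\le\rho^2$ and to $0$ for $|x|\ge\rho$. Then
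\begin{equation}\label{eq:log}
\int_{\R^3}\big(|\nabla\chi_\rho|^3+|\nabla^2\chi_\rho|^{3/2}\big)\le C|\log\rho|^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:perturb}
Let $h_i\to h$ smoothly on a compact manifold $Z$, with $Y(Z,h)>\sigma$. Let $x$ be coordinates centred at an interior point, and let $\rho_i\to0$.
\begin{enumerate}
\item Let $h_i'\to h'$ be metrics and let $w_i\in[0,1]$. Then $\tilde h_i=h_i+w_i\chi_{\rho_i}(h_i'-h_i)$ satisfies $Y(Z,\tilde h_i)>\sigma$ for large $i$.
\item If all $h_i$ are conformal to $|dx|^2$ on a fixed ball, then $Y(Z\setminus\{|x|<\rho_i\},h_i)>\sigma$ for large $i$.
\end{enumerate}
The same holds if the operation is performed at finitely many distinct points.
\end{lemma}

\begin{proof}
In either case, suppose that the claim fails along a subsequence. Then there are functions $f_i$ of unit $H^1$-norm such that
\begin{equation}\label{eq:contra}
\limsup_i\big(Q_i(f_i)-\sigma\|f_i\|_{L^6}^2\big)\le0,
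\end{equation}
where $Q_i$ is the relevant quadratic form.

(1) The metrics $\tilde h_i$ are uniformly equivalent to $h$ and converge to it almost everywhere. The difference $R_{\tilde h_i}-R_{h_i}$ is supported in $\{|x|\le\rho_i\}$, and is bounded by $C(1+|\nabla\chi_{\rho_i}|^2+|\nabla^2\chi_{\rho_i}|)$. It tends to zero in $L^{3/2}$ by \eqref{eq:log}. Let $f$ be a weak limit of the $f_i$. The curvature and boundary terms of $Q_i(f_i)$ converge to those of $Q_Z(f)$. If $f=0$, then \eqref{eq:contra} forces $f_i\to0$ in $H^1$, which is impossible. The gradient term and $-\sigma\|\cdot\|_{L^6}^2$ are lower semicontinuous. Hence $Q_Z(f)\le\sigma\|f\|^2_{L^6}$, a contradiction.

(2) We may assume $h_i=|dx|^2$ on a fixed ball. Write $B_\rho=\{|x|<\rho\}$. Expanding $|\nabla f+fx/|x|^2|^2\ge0$ and integrating by parts gives, for $\rho<\rho'$,
\[
\int_{B_{\rho'}\setminus B_\rho}|\nabla f|^2\ge\frac1\rho\int_{\partial B_\rho}f^2-\frac1{\rho'}\int_{\partial B_{\rho'}}f^2 .
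\]
The new boundary component of $Z\setminus B_\rho$ has $H=-2/\rho$. Therefore
\begin{equation}\label{eq:hardy}
Q_{Z\setminus B_\rho}(f)\ge Q_{Z\setminus B_{\rho'}}(f)+4\int_{B_{\rho'}\setminus B_\rho}|\nabla f|^2 .
\end{equation}
Extend the $f_i$ over the small balls with uniformly bounded $H^1$-norm, and let $f$ be a weak limit. If $f=0$, then \eqref{eq:contra} and \eqref{eq:hardy}, with $\rho'$ fixed, contradict the normalisation. So $f\neq0$, and lower semicontinuity gives
\[
Q_{Z\setminus B_{\rho'}}(f)\le\sigma\|f\|^2_{L^6(Z\setminus B_{\rho'})}
\]
for every small $\rho'$. By Hardy's inequality, $\frac1{\rho'}\int_{\partial B_{\rho'}}f^2\to0$ along a sequence $\rho'\to0$. Thus $Q_Z(f)\le\sigma\|f\|^2_{L^6}$, again a contradiction.
\end{proof}

\section{The natural removal of 3-discs}\label{app:disc}

\begin{proof}[Proof of Proposition \ref{prop:disc}]
Fix a continuous function $\lambda:\R\to[0,3]$, equal to $3$ on $[\Lambda/2,5\Lambda]$ and to $0$ outside $(\Lambda/4,10\Lambda)$. To a tip $p\in N_\tau$ assign the weights
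\[
w_j=\min\{1,(\lambda(S(p))-j+1)_+\},\qquad j=1,2,3 .
\]
Thus $w_{j+1}>0$ only if $w_j=1$, and all weights equal one at marked tips. By properness, locally in $s$ only finitely many continuously varying tips have a non-zero weight. We perform three operations in the disjoint balls $B_p(\frac1{40})$ about these tips. The $j$-th operation is trivial when $w_j=0$, which gives continuity as well as assertion (3).

On $B_p(\frac1{40})$ let $x$ be the unique rotationally equivariant conformal map to $(T_pN_\tau,\hg_p)$ with $dx_p={\rm id}$. We use it as a coordinate. Since $S(p)\le10\Lambda$, the part of $\{S>b\}$ in $B_p(\frac1{40})$ is a concentric ball $A_p\subset B_p(\frac1{20})$, possibly empty. On $A_p$ all the $c_u$ equal $[\hg]$.

\medskip
\noindent\emph{First operation: straightening the final class.} The class $c_\infty$ is conformally flat. Let $y$ be its developing map near $p$, with values in $T_pN_\tau$, regarded as a function of $x$. We normalise it by three conditions: $y(0)=0$; the differential $Dy(0)$ is symmetric and positive, with determinant one; and $\det Dy$ is critical at $0$. By Liouville's theorem these conditions determine $y$ uniquely, and $y=x$ on $A_p$.

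The maps $y_v=(1-v)x+vy$, $v\in[0,1]$, are diffeomorphisms on a common neighbourhood of $0$, and they fix $0$. Multiply the time-dependent vector field that generates them by a radial cutoff of small radius, and let $\Psi_v$ be the resulting isotopy. Then $\Psi_1=y$ near $0$. Each $\Psi_v$ is the identity on $A_p$, and so preserves all the domains $Z_\ell$ with $\ell>b$.

Continue the path $c_u$ by $(\Psi_{w_1v})_*c_\infty$, $v\in[0,1]$. The result is still a partial deformation of level $b$. If $w_1=1$, its final class equals $[\hg]$ on a ball about $p$ of locally uniform radius.

\medskip
\noindent\emph{Second operation: flattening the whole path.} Let $h_u\in c_u$ have the volume form of $\hg$. Replace $c_u$ by the class of
\[
h_u+w_2\,\chi_\rho(x)\,(\hg-h_u),
\]
with $\rho=\rho(s)$ small. Nothing changes at points where $c_u=[\hg]$. Hence (i) and (ii) persist, and $c_\infty$ is unchanged when $\rho$ is small.

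We also require that, for each $s$, the domain $Z_\ell$ be good for some regular value $\ell\in(b,b_1)$. To see that Lemma \ref{lem:choice} applies, fix $s_0$ and a regular value $\ell\in(b,b_1)$ for it. The tips are critical points of $S$, so they lie in the interior of $Z_\ell$ or outside it. Identify the domains $Z_\ell$ for nearby $s$, matching the coordinates $x$ near the interior tips. Suppose that the requirement failed along sequences $s_i\to s_0$ and $\rho_i\to0$. Since $c_\infty$ is unchanged, we would have $s_i\in\mP$, with the Yamabe inequality failing at some $u_i$. We may assume $u_i\to u$. As $\mP$ is closed, $s_0\in\mP$, and this contradicts Lemma \ref{lem:perturb}(1).

After this operation, if $w_2=1$ then all the $c_u$ equal $[\hg]$ on $\{|x|\le\rho^2\}$.

\medskip
\noindent\emph{Third operation: inflation.} Fix a cutoff function $\zeta$ that equals $1$ on $[\frac1{20},1]$ and vanishes near $(-\infty,\frac1{40}]$. Let $\Theta_v$ be the flow of the radial vector field
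\[
-w_3\,\zeta\big(S/S(p)\big)\,x\cdot\partial_x ,
\]
taken at all the tips simultaneously. On $B_p(\frac1{20})$ it is the conformal map $x\mapsto e^{-w_3v}x$. For a large $L=L(s)$, let $\tilde c_u$ be the path $\Theta_v^*[\hg]$, $v\in[0,L]$, parametrised on a unit interval, followed by the path $\Theta_L^*c_u$.

Condition (i) is clear. Condition (ii) holds because $\Theta_v$ maps $A_p$ conformally into itself. If $p$ is marked and $L$ is large, then $\Theta_L$ maps $B_p(\frac1{20})$ conformally into $\{|x|\le\rho^2\}$. This gives assertion (1).

It remains to prove (2). Fix $s_0$, take $\ell$ from the second operation, and put $Z=Z_\ell\setminus\mB$ for $s$ near $s_0$. Along the first part of the path, $(Z,\tilde c_u)$ is conformal to $(\Theta_v(Z),\hg)$. The balls $B_p(\frac1{40})$ lie in $\{S\ge\Lambda/160\}$, so $\Theta_v(Z)$ contains $Z_*$. If $s\in\mP$, then $Y>\sigma$ by Proposition \ref{prop:round}(6) and Lemma \ref{lem:enlarge}.

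Along the second part, $(Z,\tilde c_u)$ is conformal to $(\Theta_L(Z),c_u)$. For large $L$, the domain $\Theta_L(Z)$ arises from $Z_\ell$ by two kinds of changes.
\begin{itemize}
\item At a marked tip with $S(p)<\ell$, a round ball is removed, whose radius tends to zero as $L\to\infty$.
\item At a tip with $S(p)>\ell$, an annulus contained in $A_p$ is added. It is trivial if $w_3=0$.
\end{itemize}
Neither change affects the capped conformal manifold for $u=\infty$, so the domain remains standard. The removals preserve the Yamabe inequalities for all large $L$, uniformly for $s$ near $s_0$. This follows from Lemma \ref{lem:perturb}(2), by the same argument with sequences as above. The additions preserve them by Lemma \ref{lem:enlarge}. So Lemma \ref{lem:choice} provides $L(s)$, and $Z$ is good.

Every step used only $\hg$, the classes $c_u$, fixed cutoff functions and invariant functions of $s$. Hence $(\tilde c_u)$ is natural.
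\end{proof}

\end{document}
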